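\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\makeatletter
\long\def\unmarkedfootnote#1{{\long\def\@makefntext##1{##1}\footnotetext{#1}}}
\makeatother

\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\Bt}{\widetilde B}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}

\title{Local boundedness of the gradient for Uhlenbeck systems\\ with arbitrary superlinear growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finite energy solutions to elliptic systems whose coefficient depends only on the modulus of the gradient are shown to be locally Lipschitz continuous. The underlying integrand is only required to be convex and superlinear. No upper growth condition, bound on the ellipticity ratio, differentiability or strict convexity is imposed. An explicit gradient estimate is given, and local minimizers are treated as well.
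\end{abstract}

\unmarkedfootnote{\noindent{\it Mathematics Subject Classification:} 35B45, 35J70, 49N60.\\
{\it Keywords:} Uhlenbeck structure, nonuniform ellipticity, general growth, Lipschitz regularity, level sets, isoperimetric inequality.}

\section{Introduction}\label{intro}

This paper deals with the elliptic system
\begin{equation}\label{system}
\dv\big(a(|\nabla \uu|)\nabla \uu\big)=0\qquad\text{in }\Omega,
\end{equation}
and with the functional
\begin{equation}\label{functional}
\int_\Omega B(|\nabla \uu|)\,dx ,
\end{equation}
whose Euler system is \eqref{system} when $B'(t)=b(t)=a(t)t$. The set $\Omega$ is open in $\R^n$, $n\ge2$, and $\uu$ takes values in $\R^N$, $N\geq 1$.

We show that every solution with locally finite energy has a locally bounded gradient, provided only that $b$ is non-decreasing and unbounded. The function $B$ may grow arbitrarily fast, or barely faster than linearly, and may switch between the two behaviours infinitely often. It may have corners and affine pieces.

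Gradient regularity for \eqref{system} with $B(t)=t^p$ is due to Ural'tseva \cite{Ur} and Uhlenbeck \cite{Uh} for $p\ge2$; see \cite{AF} for $p<2$. The theory was extended in \cite{Li} for equations, and in \cite{DSV} for systems, to functions satisfying the uniform ellipticity condition
\begin{equation}\label{uniform}
0<\inf_{t>0}\frac{tb'(t)}{b(t)}\le\sup_{t>0}\frac{tb'(t)}{b(t)}<\infty .
\end{equation}
The radial form of the integrand matters. Without it, minimizers of uniformly convex vectorial integrals can be singular \cite{SY}. So can scalar minimizers, if the lower and upper growth exponents $p$ and $q$ of the integrand are too far apart \cite{Gia,Ma1}. For this reason the theory of non-uniformly elliptic integrals comes with restrictions on $q/p$; see \cite{Ma1,BM,BS}.

The study of \eqref{functional} beyond \eqref{uniform} was undertaken by Marcellini \cite{Ma2}, who covered exponential and other fast growths. Nearly linear growth is considered in \cite{MS,FM}. Conditions that allow for both slow and fast growth are found in \cite{MP,DiM}, and problems with data and coefficients in \cite{BM,DeM}. In these contributions $B''$ is subject to quantitative bounds, which tie it to $B'(t)/t$, to $B$, or to given powers. Very recently, Ok \cite{Ok} has obtained H\"older continuity, integrability to every finite power, and boundedness of the gradient for systems with Uhlenbeck structure, under different $(p,q)$-growth assumptions. To our knowledge it has remained open, even for $N=1$, whether convexity and superlinearity alone yield Lipschitz regularity. We answer this question in the affirmative.

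Our starting point is the method of Cianchi and Maz'ya \cite{CM}. They multiply the system by $\Delta\uu$, integrate over the level sets of $|\nabla\uu|$, and conclude by an isoperimetric inequality. Condition \eqref{uniform} is what allows them to control the full gradient of $|\nabla \uu|$ on the level surfaces. We observe that, in terms of
\[
\tau=\log|\nabla\uu|\qquad\text{and}\qquad\beta=\log b(|\nabla\uu|),
\]
the same identity does not contain $b'$ at all. It controls the derivatives of $\beta$ in the directions of the rows of $\nabla\uu$, and those of $\tau$ in the complementary directions. Where $b$ is very flat, or very steep, only one of the two bounds carries information, and the perimeter of the level sets is out of reach.

We therefore replace the isoperimetric inequality by two tools, one for each family of directions. The first is a Poincar\'e inequality whose constant is small when a level set is small. It comes from comparing $\uu$ with a mollification of itself, and the test function resembles the one used for transport densities in \cite{DEP}. The second is a barrier. It is obtained by a minimax argument from the mass transport proof of the isoperimetric inequality, in the form given by Serre \cite{Se} for positive symmetric tensors. We tilt the level sets of $|\nabla\uu|$ by this barrier, and run De Giorgi's iteration on the tilted sets, near a suitable point of the graph of $b$.

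\section{Main results}\label{main}

Throughout, $B:[0,\infty)\to[0,\infty)$ is a function such that
\begin{equation}\label{hyp}
B\text{ is convex},\qquad B(0)=0,\qquad \lim_{t\to\infty}\frac{B(t)}t=\infty .
\end{equation}
Its Young conjugate is $\Bt(y)=\sup_{t\ge0}(ty-B(t))$. We write $b$ and $b^{-1}$ for the right derivatives of $B$ and $\Bt$. They are finite, non-decreasing and right-continuous, and $b^{-1}(y)=\inf\{t:b(t)>y\}$. The symbol $\BB_r$ stands for a ball of radius $r$. Balls in the same formula are concentric.

A function $\uu\in W^{1,1}_{\loc}(\Omega,\R^N)$ is called a \emph{finite energy solution} to \eqref{system} if there is a field $\sigma\in L^1_{\loc}(\Omega,\R^{N\times n})$ such that $\dv\sigma=0$ in the sense of distributions and
\begin{equation}\label{solution}
B(|\nabla\uu|)+\Bt(|\sigma|)=\sigma\cdot\nabla\uu\in L^1_{\loc}(\Omega).
\end{equation}
If $b$ is continuous and $b(0)=0$, this just means that $\sigma=a(|\nabla\uu|)\nabla\uu$ is divergence free and that $|\nabla\uu|\,b(|\nabla\uu|)$ is locally integrable. In general, the equality in \eqref{solution} says that $\sigma$ is a subgradient of $\xi\mapsto B(|\xi|)$ at $\nabla\uu$.

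\begin{theorem}\label{thm1}
Assume \eqref{hyp}, and let $\uu$ be a finite energy solution to \eqref{system}. Then $\uu$ is locally Lipschitz continuous in $\Omega$. More precisely, there is a constant $C=C(n)$ with the following property. If $\BB_{4R}\Subset\Omega$, and $t_*>0$ is such that $b(t_*)>0$ and
\begin{equation}\label{tstar}
t_*b(t_*)\ge \frac{C}{|\BB_{4R}|}\int_{\BB_{4R}}\sigma\cdot\nabla\uu\,dx,
\end{equation}
then
\begin{equation}\label{estimate}
\|\nabla\uu\|_{L^\infty(\BB_R)}\le b^{-1}\Big(8\,b\big(C\,b^{-1}(3\,b(t_*))\big)\Big).
\end{equation}
\end{theorem}

Recall that $B\in\Delta_2$ means that $B(2t)\le cB(t)$ for some $c$ and all $t\geq 0$. For doubling functions, \eqref{estimate} reduces to the estimate familiar from the uniformly elliptic case, although neither inequality in \eqref{uniform} need hold.

\begin{corollary}\label{cor}
Let $B$ and $\uu$ be as in Theorem \ref{thm1}, and assume that $B,\Bt\in\Delta_2$. Then
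\[
\|B(|\nabla\uu|)\|_{L^\infty(\BB_R)}\le \frac{C}{|\BB_{4R}|}\int_{\BB_{4R}}B(|\nabla\uu|)\,dx
\]
whenever $\BB_{4R}\Subset\Omega$, where $C$ depends only on $n$ and on the two $\Delta_2$-constants.
\end{corollary}

A function $\uu\in W^{1,1}_{\loc}(\Omega,\R^N)$ is a \emph{local minimizer} of \eqref{functional} if
\[
\int_{\Omega'}B(|\nabla\uu|)\,dx<\infty\qquad\text{and}\qquad\int_{\Omega'}B(|\nabla\uu|)\,dx\le\int_{\Omega'}B(|\nabla\vv|)\,dx
\]
for every open set $\Omega'\Subset\Omega$ and every $\vv\in\uu+W^{1,1}_0(\Omega',\R^N)$.

\begin{theorem}\label{thm2}
Assume \eqref{hyp}, and let $\uu$ be a local minimizer of \eqref{functional}. Then $\uu$ is locally Lipschitz continuous in each of the following cases:
\begin{itemize}
\item[(i)] $N=1$;
\item[(ii)] $N\ge1$, and $B(\lambda|\nabla\uu|)\in L^1_{\loc}(\Omega)$ for some $\lambda>1$.
\end{itemize}
In particular, if $B\in\Delta_2$, every local minimizer is locally Lipschitz continuous, for every $N$.
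\end{theorem}

\begin{remark}
Superlinearity cannot be dropped from \eqref{hyp}, and the conclusion cannot be improved to $C^1$ regularity. Indeed, suppose that $b$ is constant on an interval $I\subset(0,\infty)$. Then $u(x)=g(x_1)$ is a finite energy solution whenever $g'$ is locally integrable with values in the interior of $I$.
\end{remark}

\begin{remark}
If $\xi\mapsto B(|\xi|)$ is smooth and $b'>0$ on $[0,\infty)$, then every finite energy solution is smooth, whatever the behaviour of $B''$ at infinity. By Theorem \ref{thm1}, one may modify $b$ outside the local range of $|\nabla\uu|$ so that \eqref{uniform} holds, and then apply \cite{DSV} and the Schauder theory. For instance, if $t^{p-2}\le B''(t)\le t^{q-2}$ for large $t$, with $1<p\le q$, no restriction on $q/p$ is needed.
\end{remark}

\begin{remark}
When $N>1$ and $B\notin\Delta_2$, a local minimizer is not known to us to be a finite energy solution. We do not know whether the integrability assumption in case (ii) of Theorem \ref{thm2} can be removed.
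\end{remark}

\section{The function $b$}\label{secb}

We call $b$ \emph{regular} if $b\in C^\infty([0,\infty))$, $b(0)=0$, $b'>0$, and $b'$ is constant near $0$ and near infinity. In this case the Dirichlet problem for \eqref{system} in a ball, with datum in $W^{1,2}$, has a unique solution in $W^{1,2}$. This solution is locally of class $C^{1,\alpha}$ by \cite{DSV}, and hence smooth in the interior.

\begin{lemma}\label{approx}
Assume \eqref{hyp}. There are regular functions $b_j$, with primitives $B_j$ vanishing at $0$, such that:
\begin{itemize}
\item[(i)] $b_j(t)\to b(t)$ at every continuity point $t>0$ of $b$;
\item[(ii)] if $\limsup s_j\le s$, then $\limsup b_j(s_j)\le b(s)$ and $\limsup b_j^{-1}(s_j)\le b^{-1}(s)$;
\item[(iii)] $B_j\to B$ and $\Bt_j\to\Bt$ locally uniformly in $[0,\infty)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $b_j(t)$ be the sum of $t/j$ and of the mollification of $\min\{b,j\}\chi_{[2/j,\infty)}$ with radius $1/j$. Then $b_j$ is regular and (i) holds. Property (ii) follows from (i) by monotonicity, on using continuity points of $b$ slightly larger than $s$ and than $b^{-1}(s)$, respectively. The convergence of $B_j$ follows by dominated convergence. By (ii), for $y$ in a bounded set the supremum defining $\Bt_j(y)$ is attained in a bounded set independent of $j$. This gives the convergence of $\Bt_j$.
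\end{proof}

The next lemma selects the level at which we shall work. In logarithmic coordinates, the graph of $b$ is not too steep just below this level, and not too flat above it. The proof is in the spirit of Borel's growth lemma.

\begin{lemma}\label{level}
Let $b$ be regular and let $t_*>0$. There are $t_1>t_*$, $w\in(0,1]$ and $\Lambda\ge1$ such that
\begin{gather}
b(e^{-w}t_1)\ge\max\{e\,b(t_*),\,e^{-2}b(t_1)\},\label{L}\\
\min\Big\{\log\frac t{t_1},1\Big\}\le\Lambda\log\frac{b(t)}{b(t_1)}\qquad\text{for }t>t_1,\label{Rr}\\
\Big(\frac\Lambda{w^3}\Big)^{2n}\le(12n)^{2n}\,\frac{t_1b(t_1)}{t_*b(t_*)},\label{S}\\
b(t_1)\le e^2\,b\big(e^{6n}\,b^{-1}(e\,b(t_*))\big).\label{U}
\end{gather}
\end{lemma}

\begin{proof}
Set $\varepsilon=\frac1{6n}$, and
\[
T(y)=\log\big(b^{-1}(e^yb(t_*))/t_*\big)\qquad\text{for }y\ge0 .
\]
The function $T$ is continuous, increasing and unbounded, and $T(0)=0$. Hence there is a least integer $k\ge1$ with $T(k+1)-T(k)\ge e^{-\varepsilon k}$, and
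\begin{equation}\label{Tk}
T(k)\le T(1)+\sum_{i\ge1}e^{-\varepsilon i}\le T(1)+6n .
\end{equation}
The function $y\mapsto e^{-\varepsilon T(y)}+y-k-1$ is less than $1$ at $k+1$, and larger than $1$ for $y\geq k+2$. Its minimum over $[k+1,\infty)$ is thus attained at some $y_1\in[k+1,k+2]$. Define
\[
t_1=t_*e^{T(y_1)},\qquad w=e^{-\varepsilon k},\qquad\Lambda=\frac2\varepsilon\,e^{\varepsilon T(y_1)} ,
\]
so that $b(t_1)=e^{y_1}b(t_*)$.

Since $T(y_1)-w\ge T(k)$, we have $b(e^{-w}t_1)\ge e^kb(t_*)$, which gives \eqref{L}. For $y>y_1$, minimality yields
\[
1-e^{-\varepsilon(T(y)-T(y_1))}\le e^{\varepsilon T(y_1)}(y-y_1).
\]
The left-hand side is at least $\frac\varepsilon2\min\{T(y)-T(y_1),1\}$, whence \eqref{Rr}. Next, $\Lambda^{2n}=(12n)^{2n}(t_1/t_*)^{1/3}$ and $w^{-6n}=e^k\le b(t_1)/b(t_*)$. This proves \eqref{S}. Finally, $b(t_1)\le e^2b(t_*e^{T(k)})$, and \eqref{U} follows from \eqref{Tk}.
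\end{proof}

\section{Differential and geometric inequalities}\label{secineq}

In this section $b$ is regular, $\uu$ is a smooth solution to \eqref{system} in a ball, and $\sigma=a(|\nabla\uu|)\nabla\uu$. From now on, $C$ and $c$ denote positive constants depending only on $n$. We set
\[
W=\sigma\cdot\nabla\uu=|\nabla\uu|\,b(|\nabla\uu|).
\]
In the open set $\{\nabla\uu\ne0\}$ we define
\[
\tau=\log|\nabla\uu|,\qquad\beta=\log b(|\nabla\uu|),\qquad Z=\frac{\nabla\uu}{|\nabla\uu|},\qquad G=Z^TZ ,
\]
and
\[
P=(I-G)\nabla\tau,\qquad Q=G\nabla\beta .
\]
Elsewhere we put $\tau=\beta=-\infty$. The $n\times n$ matrix $G$ is symmetric, with $0\le G\le I$ and $\operatorname{tr}G=1$. Note that $\nabla\beta$ is a positive multiple of $\nabla\tau$ at every point.

Identity \eqref{bochner} below is the one behind the differential inequality of \cite[Section 5]{CM}, written in these variables.

\begin{lemma}\label{pointwise}
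In $\{\nabla\uu\neq0\}$ one has
\begin{gather}
\dv\big(W(P+Q)\big)=W\big(|\nabla Z|^2+\nabla\tau\cdot\nabla\beta\big),\label{bochner}\\
\dv G=P-Q,\label{divG}\\
|P|^2\le P\cdot\nabla\tau\le2|\nabla Z|^2,\qquad|Q|^2\le Q\cdot\nabla\beta=|Z\nabla\beta|^2\le n|\nabla Z|^2 .\label{PQ}
\end{gather}
\end{lemma}

\begin{proof}
Let $Z_i$ and $\sigma_i$ be the columns of $Z$ and $\sigma$, and sum over repeated indices. The system and the symmetry of the second derivatives of $\uu$ read
\begin{equation}\label{divcurl}
\partial_iZ_i=-Z\nabla\beta,\qquad\partial_iZ_k-\partial_kZ_i=Z_i\partial_k\tau-Z_k\partial_i\tau .
\end{equation}
The squares of the right-hand sides of the second equation add up to $2P\cdot\nabla\tau$. Together with $0\le G\le I$, this gives \eqref{PQ}. Since $Z_k\cdot\partial_iZ_k=0$, we also get $Z_k\cdot\partial_kZ_i=P_i$ and $Z_i\cdot\partial_kZ_k=-Q_i$, whence \eqref{divG}.

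Multiplying the system by $\Delta\uu$ yields
\[
0=\Delta\uu\cdot\dv\sigma=\dv(\sigma^T\Delta\uu)-\partial_k(\sigma_i\cdot\partial_k\partial_i\uu)+\partial_k\sigma_i\cdot\partial_k\partial_i\uu .
\]
Here $\partial_k\partial_i\uu=e^\tau(\partial_kZ_i+Z_i\partial_k\tau)$ and $\partial_k\sigma_i=e^\beta(\partial_kZ_i+Z_i\partial_k\beta)$. Therefore
\[
\sigma^T\Delta\uu=WG(\nabla\tau-\nabla\beta),\quad\sigma_i\cdot\partial_k\partial_i\uu=W\partial_k\tau,\quad\partial_k\sigma_i\cdot\partial_k\partial_i\uu=W(|\nabla Z|^2+\nabla\tau\cdot\nabla\beta),
\]
and \eqref{bochner} follows.
\end{proof}

Integration over the level sets of $|\nabla\uu|$ now produces inequalities whose constants do not depend on $b$.

\begin{lemma}\label{levelsets}
Let $t_0>0$, and let $\eta$ be Lipschitz continuous with compact support. Then
\begin{align}
\int_{\{|\nabla\uu|>t_0\}}\eta^2W|\nabla Z|^2dx&\le C\int_{\{|\nabla\uu|>t_0\}}W|\nabla\eta|^2dx,\label{C0}\\
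\int_{\{|\nabla\uu|>t_0\}}\eta^2W|Z\nabla\beta|^2dx&\le C\int\min\{(\beta-\log b(t_0))_+,1\}\,W|\nabla\eta|^2dx,\label{C1}\\
\int_{\{|\nabla\uu|>t_0\}}\eta^2W|P|^2dx&\le C\int\min\{(\tau-\log t_0)_+,1\}\,W|\nabla\eta|^2dx.\label{C2}
\end{align}
\end{lemma}

\begin{proof}
Let $\varphi$ be a non-decreasing Lipschitz function of $|\nabla\uu|$ which vanishes if $|\nabla\uu|\le t_0$. Multiply \eqref{bochner} by $\eta^2\varphi$ and integrate. By \eqref{PQ} and Young's inequality,
\[
\int\eta^2W\big(\tfrac12\varphi|\nabla Z|^2+P\cdot\nabla\varphi+Q\cdot\nabla\varphi\big)\,dx\le C\int\varphi W|\nabla\eta|^2dx .
\]
All three terms on the left are non-negative. Letting $\varphi$ increase to $\chi_{\{|\nabla\uu|>t_0\}}$ gives \eqref{C0}. For \eqref{C1} and \eqref{C2}, let $\varphi$ be the minimum that appears on the right-hand side. Use $Q\cdot\nabla\varphi$, respectively $P\cdot\nabla\varphi$, where $0<\varphi<1$, and use the term $|\nabla Z|^2$ with \eqref{PQ} where $\varphi=1$.
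\end{proof}

We shall need an oscillation bound which is also independent of $b$.

\begin{lemma}\label{osc}
Assume that $b(1)=1$ and that $\int_{\BB_{2r}}W\,dx\le2|\BB_{2r}|$. Then $|\uu(x)-\uu(x')|\le Cr$ for $x,x'\in\BB_r$.
\end{lemma}

\begin{proof}
By scaling, let $2r=1$. Let $\overline\uu$ be the mean of $\uu$ over $\BB_1$, and $y=|\uu-\overline\uu|$. Since $|\nabla\uu|\le1+W$, we have $\int_{\BB_1}y\,dx\le C$. For $k\geq1$ and $\frac12\le s\le1$, set
\[
A(k,s)=\{y>k\}\cap\BB_s,\qquad U(k,s)=\int_{A(k,s)}(1+W)\,dx .
\]
Then $|A(k,1)|\le C/k\le\frac12|\BB_{1/2}|$ if $k\ge k_0(n)$. For such $k$, \cite[Lemma 7.16]{GT} gives
\[
(y(x)-k)_+\le C\int_{A(k,s)}\frac{|\nabla\uu(x')|}{|x-x'|^{n-1}}\,dx'\qquad\text{for }x\in\BB_s .
\]
As $b$ is increasing, $b(|\nabla\uu(x)|)\,|\nabla\uu(x')|\le W(x)+W(x')$. Moreover, $\int_A|x-x'|^{1-n}dx'\le C|A|^{1/n}$ for every measurable set $A$. Hence
\begin{equation}\label{osc1}
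\int_{A(k,s)}\big(1+b(|\nabla\uu|)\big)(y-k)\,dx\le C|A(k,s)|^{1/n}\,U(k,s).
\end{equation}
Let $k'>k$ and $\frac12\le s'<s$, and let $\eta$ be a cut-off function between $\BB_{s'}$ and $\BB_s$. Testing the system with $\eta\,(1-k/y)_+(\uu-\overline\uu)$ and dropping a non-negative term, we find
\[
\int\eta\,(1-k/y)_+W\,dx\le\frac C{s-s'}\int_{A(k,s)}b(|\nabla\uu|)(y-k)\,dx .
\]
Together with \eqref{osc1}, this yields
\[
U(k',s')\le\frac{Ck'}{(k'-k)(s-s')}\,|A(k,s)|^{1/n}\,U(k,s).
\]
In particular, $U(2k,\frac34)\le Ck^{-1/n}$. Now iterate, using $|A|\le U$, with levels increasing from $2k$ to $4k$ and radii decreasing from $\frac34$ to $\frac12$. If $k=k(n)$ is large enough, \cite[Lemma 7.1]{Gi} gives $U(4k,\frac12)=0$.
\end{proof}

The last lemma of this section provides the barrier. Inequality \eqref{barrier} is a weak form of $\operatorname{tr}((I-G)\nabla^2\psi)\ge1$.

\begin{lemma}\label{barrierlemma}
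There is $\delta_0=\delta_0(n)>0$ with the following property. Assume that $\uu$ is a smooth solution in $\BB_2=\BB_2(0)$, and that $\int_{\BB_2}W\,dx\le\delta_0\,t_*b(t_*)$ for some $t_*>0$. Let
\[
O=\{x\in\BB_1:\ b(|\nabla\uu|)>e\,b(t_*)\}.
\]
Then there is a convex function $\theta$ on $\R^n$, with $\theta(0)=0$ and $|\nabla\theta|\le1$, such that $\psi=1-|x|^2+\frac18\theta$ satisfies
\begin{equation}\label{barrier}
-\int\nabla\psi\cdot\dv\big(\omega(I-G)\big)\,dx\ge\int\omega\,dx
\end{equation}
for every Lipschitz function $\omega\ge0$ with compact support in $O$.
\end{lemma}

\begin{proof}
We may assume that $O\ne\emptyset$. Let $\eta$ be a cut-off function between $\BB_1$ and $\BB_2$, and let
\[
F=\eta\min\{(\beta-\log b(t_*))_+,1\}.
\]
Then $F=1$ in $O$. By \eqref{divG} and \eqref{PQ},
\[
|\dv(FG)|\le C\big(|\nabla\eta|+\eta|\nabla Z|\big)\chi_{\{|\nabla\uu|>t_*\}} .
\]
On $\{|\nabla\uu|>t_*\}$ we have $W\ge t_*b(t_*)$. Thus \eqref{C0} and H\"older's inequality give
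\begin{equation}\label{perimeter}
\int|\dv(FG)|\,dx\le m,\qquad\text{where }m=C\delta_0 .
\end{equation}

Let $\mathcal C$ be the set of convex functions $\theta$ on $\R^n$ with $\theta(0)=0$ and $|\nabla\theta|\le1$. Let $\mathcal D$ be the set of Lipschitz functions $\omega\ge0$ with compact support in $O$ and $\int\omega\,dx=1$. Define
\[
J(\theta,\omega)=-\int\nabla\theta\cdot\dv\big(\omega(I-G)\big)\,dx .
\]
Fix $\omega\in\mathcal D$. By the theorems of Brenier \cite{Br} and McCann \cite[Theorem 4.4]{Mc}, there is $\theta\in\mathcal C$ whose gradient pushes $\omega\,dx$ forward to the normalized Lebesgue measure on $\BB_1$, and whose Alexandrov Hessian satisfies $\det\nabla^2\theta=|\BB_1|\,\omega$ a.e.\ in $\{\omega>0\}$.

Given $\lambda>0$, consider the positive semi-definite matrix field $T=\omega(I-G)+\lambda FG$. If $g_1,\dots,g_n$ are the eigenvalues of $G$, then in $\{\omega>0\}$
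\[
\det T=\prod_{i=1}^n\big((1-g_i)\omega+g_i\lambda\big)\ge\prod_{i=1}^n\omega^{1-g_i}\lambda^{g_i}=\lambda\,\omega^{n-1}.
\]
The singular part of the distributional Hessian of $\theta$ is positive semi-definite. Hence, by \eqref{perimeter} and the arithmetic-geometric mean inequality,
\begin{align*}
J(\theta,\omega)+\lambda m&\ge-\int\nabla\theta\cdot\dv T\,dx\ge\int\operatorname{tr}(T\nabla^2\theta)\,dx\\
&\ge n\int_{\{\omega>0\}}(\det T\,\det\nabla^2\theta)^{1/n}dx\ge n(\lambda|\BB_1|)^{1/n}.
\end{align*}
The choice $\lambda=|\BB_1|^{\frac1{n-1}}m^{-\frac n{n-1}}$ gives $J(\theta,\omega)\ge(n-1)(|\BB_1|/m)^{\frac1{n-1}}$. This is at least $16n$ if $\delta_0$ is small.

The sets $\mathcal C$ and $\mathcal D$ are convex, and $\mathcal C$ is compact for the locally uniform convergence. The function $J$ is affine in each variable and continuous in $\theta$. By the minimax theorem \cite{Fa}, there is a single $\theta\in\mathcal C$ such that $J(\theta,\omega)\ge16n$ for all $\omega\in\mathcal D$. Since $\operatorname{tr}(I-G)=n-1$, the left-hand side of \eqref{barrier} is then at least $(2n-2(n-1))\int\omega\,dx$.
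\end{proof}

\section{Proof of the main results}\label{secproof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By translation and scaling, we may assume that $\BB_{4R}=\BB_2(0)$. The proof has five steps. In the first four, $b$ is regular and $\uu$ is smooth in $\BB_2$. We show there that, for a suitable $\delta=\delta(n)\in(0,\delta_0]$,
\begin{equation}\label{apriori}
\int_{\BB_2}W\,dx\le\delta\,t_*b(t_*)\quad\Longrightarrow\quad\sup_{\BB_{1/2}}b(|\nabla\uu|)\le e^2\,b\big(e^{6n}\,b^{-1}(e\,b(t_*))\big).
\end{equation}

\medskip\noindent{\bf Step 1. Tilted level sets.}
Let $t_1,w,\Lambda$ be given by Lemma \ref{level}, and $\psi$ by Lemma \ref{barrierlemma}. Then
\begin{equation}\label{psi}
|\nabla\psi|\le5\ \text{ and }\ \psi\le\tfrac98\ \text{ in }\BB_2,\qquad\psi\ge\tfrac58\ \text{ in }\BB_{1/2},\qquad\psi\le\tfrac18\ \text{ outside }\BB_1 .
\end{equation}
Replace $\uu$ by $\uu/t_1$ and $b(t)$ by $b(t_1t)/b(t_1)$. This does not affect $G$, and we now have $t_1=1$ and $b(1)=1$. Properties \eqref{L}--\eqref{S} imply that
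\begin{gather}
\beta>-2\ \text{ in }\{\tau>-w\},\qquad\BB_1\cap\{\tau>-w\}\subset O,\label{L'}\\
\min\{\tau_+,1\}\le\Lambda\min\{\beta_+,1\},\label{R'}\\
\int_{\BB_2}W\,dx\le C\delta\,(w^3/\Lambda)^{2n}.\label{S'}
\end{gather}
By \eqref{U}, it suffices to prove that $|\nabla\uu|\le1$ in $\BB_{1/2}$.

For $\frac14\le\ell\le\frac12$, define
\[
v=\psi+\frac{\min\{\tau,0\}}w,\qquad S(\ell)=\{x\in\BB_2:v>\ell\},\qquad Y(\ell)=\int_{S(\ell)}W\,dx .
\]
By \eqref{psi}, $\psi>\frac14$ and $\tau>-\frac78w$ in $S(\ell)$. Thus $S(\ell)$ is an open set with compact closure in $O$, and
\begin{equation}\label{comparable}
|\nabla\uu|\le e^2W\qquad\text{in }S(\ell).
\end{equation}
We take $\delta$ so small that $Y(\frac14)\le1$, and claim that
\begin{equation}\label{key}
Y(\ell+6h)\le\frac{C\Lambda}{w^3h^6}\,Y(\ell)^{1+\frac1{2n}}\qquad\text{if }\tfrac14\le\ell<\ell+6h\le\tfrac12 .
\end{equation}
Fix such $\ell$ and $h$. Write $Y=Y(\ell)$, which we may suppose positive, and set
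\[
r=\Big(\frac{MY}{wh}\Big)^{1/n},
\]
where $M=M(n)$ is a large constant to be chosen. If $r>h/10$, then $Y^{\frac1{2n}}\ge c\,wh$, and \eqref{key} is trivial. So assume that $r\le h/10$.

\medskip\noindent{\bf Step 2. The derivatives of $\beta$.}
For integers $0\le j\le1/h$ and $i\ge0$, let $\tau_j=-jwh$, and
\[
D_j^i=\{\psi>\ell+(j+i)h\},\qquad\eta_j^i=\min\Big\{\frac{(\psi-\ell-(j+i)h)_+}h,1\Big\}.
\]
Then $\eta_j^i$ vanishes outside $D_j^i$, equals $1$ in $D_j^{i+1}$, and $|\nabla\eta_j^i|\le5/h$. By the definition of $v$,
\begin{equation}\label{inclusion}
D_j^1\cap\{\tau>\tau_j-wh\}\subset S(\ell),\qquad S(\ell+5h)\subset\bigcup_j\big(D_j^4\cap\{\tau>\tau_j\}\big).
\end{equation}
For the second inclusion, given a point of $S(\ell+5h)$, take the least $j$ for which $\tau>\tau_j$.

Let $\widetilde\uu$ be the mollification of $\uu$ by a fixed standard kernel scaled to radius $r$. If $x\in D_j^2$, then $\BB_{2r}(x)\subset D_j^1$. By \eqref{inclusion}, every point of $\BB_{2r}(x)$ either lies in $S(\ell)$, or satisfies $\tau\le\tau_j-wh$ and hence $W\le1$. In view of \eqref{comparable},
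\[
\frac1{|\BB_{2r}|}\int_{\BB_{2r}(x)}W\,dx'\le1+\frac{CY}{r^n},\qquad|\nabla\widetilde\uu(x)|\le e^{\tau_j-wh}+\frac{CY}{r^n}.
\]
Here $Y/r^n=wh/M$, $e^{-wh}\le1-\frac{wh}2$ and $e^{\tau_j}\ge e^{-1}$. If $M$ is large enough, we infer, using Lemma \ref{osc}, that
\begin{equation}\label{mollified}
|\uu-\widetilde\uu|\le Cr\ \text{ in }D_j^2,\qquad|\nabla\widetilde\uu|\le\Big(1-\frac{wh}4\Big)|\nabla\uu|\ \text{ in }D_j^2\cap\{\tau>\tau_j\}.
\end{equation}

Set $\varphi_j=\min\{(\beta-\log b(e^{\tau_j}))_+,1\}$, which vanishes outside $\{\tau>\tau_j\}$. Test the system with $\eta\varphi_j(\uu-\widetilde\uu)$, where $\eta=\eta_j^2$. We have $|\sigma\nabla\varphi_j|\le|\sigma||Z\nabla\beta|$ and $|\sigma|\le eW$ in $\{\tau>\tau_j\}$. Therefore \eqref{mollified} gives
\[
\frac{wh}4\int\eta\varphi_jW\,dx\le\int\eta\varphi_j\,\sigma\cdot(\nabla\uu-\nabla\widetilde\uu)\,dx\le Cr\int_{\{\tau>\tau_j\}}W\big(|\nabla\eta|+\eta|Z\nabla\beta|\big)\,dx .
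\]
By \eqref{PQ}, \eqref{C0}, \eqref{inclusion} and H\"older's inequality, the last integral is at most $CY/h$. Hence
\begin{equation}\label{excess}
\int_{D_j^3}\varphi_jW\,dx\le\frac{CrY}{wh^2}.
\end{equation}

Now apply \eqref{C1} with $t_0=e^{\tau_j}$ and $\eta=\eta_j^3$, and use \eqref{excess}. Summing over $j$ and recalling \eqref{inclusion}, we bound $\int_{S(\ell+5h)}W|Z\nabla\beta|^2dx$ by $CrY/(wh^5)$. Next apply \eqref{C2} with $t_0=1$ and $\eta=\eta_0^3$. By \eqref{R'} and \eqref{excess} with $j=0$, its right-hand side is at most $C\Lambda rY/(wh^4)$. Finally, $\varphi_0=1$ in $\{\beta>1\}$, and $S(\ell+5h)\subset D_0^4$. Since $r\le CY^{1/n}/(wh)$, we conclude that
\begin{equation}\label{small}
\int_{S(\ell+5h)}W\Big(|Z\nabla\beta|^2+\chi_{\{\tau>0\}}|P|^2+\chi_{\{\beta>1\}}\Big)dx\le CK,\qquad K=\frac{\Lambda\,Y^{1+\frac1n}}{w^2h^6}.
\end{equation}

\medskip\noindent{\bf Step 3. Use of the barrier.}
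Let
\[
f=\min\Big\{\frac{(v-\ell-5h)_+}h,1\Big\},\qquad f'=\frac1h\,\chi_{\{\ell+5h<v<\ell+6h\}} .
\]
The function $f$ is Lipschitz continuous, has compact support in $O$, and $\nabla f=f'\nabla v$ a.e. Since $e^\tau=We^{-\beta}$, identity \eqref{bochner} gives
\[
\dv\big(e^\tau(P+Q)\big)=e^\tau\big(|\nabla Z|^2+G\nabla\tau\cdot\nabla\beta-|Z\nabla\beta|^2\big)\ge-e^\tau|Z\nabla\beta|^2 .
\]
Thus
\begin{equation}\label{tested}
\int f'e^\tau(P+Q)\cdot\nabla v\,dx\le\int fe^\tau|Z\nabla\beta|^2dx .
\end{equation}
Almost everywhere in $S(\ell)$ we have $\nabla v=\nabla\psi+w^{-1}\chi_{\{\tau<0\}}\nabla\tau$, and $P=0$ a.e.\ in $\{\tau=0\}$. As $Q\cdot\nabla\tau\ge0$, it follows that $Q\cdot\nabla v\ge-5|Q|$. Also $\chi_{\{\tau<0\}}P=w(I-G)(\nabla v-\nabla\psi)$, and so
\begin{align*}
P\cdot\nabla v&=w(I-G)\nabla v\cdot\nabla v-w(I-G)\nabla\psi\cdot\nabla v+\chi_{\{\tau>0\}}P\cdot\nabla\psi\\
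&\ge-w(I-G)\nabla\psi\cdot\nabla v-5\chi_{\{\tau>0\}}|P| .
\end{align*}
Inserting these inequalities into \eqref{tested}, we obtain
\begin{equation}\label{upper}
-w\int e^\tau\nabla\psi\cdot(I-G)\nabla f\,dx\le\int fe^\tau|Z\nabla\beta|^2dx+5\int f'e^\tau\big(|Q|+\chi_{\{\tau>0\}}|P|\big)\,dx .
\end{equation}
On the other hand, \eqref{divG} gives
\[
\dv\big(fe^\tau(I-G)\big)=e^\tau(I-G)\nabla f+fe^\tau Q .
\]
Hence \eqref{barrier}, with $\omega=fe^\tau$, yields
\begin{equation}\label{lower}
-\int e^\tau\nabla\psi\cdot(I-G)\nabla f\,dx\ge\int fe^\tau dx-5\int fe^\tau|Q|\,dx .
\end{equation}
Combine \eqref{upper} and \eqref{lower}. Recalling \eqref{comparable} and $|Q|\le|Z\nabla\beta|$, and using \eqref{small} and H\"older's inequality, we get
\[
w\int_{S(\ell+6h)}e^\tau dx\le CK+\frac Ch(KY)^{1/2}.
\]
In $\{\beta\le1\}$ one has $W\le e^{1+\tau}$. The integral of $W$ over $S(\ell+6h)\cap\{\beta>1\}$ is bounded in \eqref{small}. Therefore
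\[
Y(\ell+6h)\le\frac Cw\Big(K+\frac{(KY)^{1/2}}h\Big).
\]
Since $Y\le1$, this implies \eqref{key}.

\medskip\noindent{\bf Step 4. Iteration.}
Let $Y_i=Y(\frac12-2^{-i-2})$ for $i\ge0$. By \eqref{key},
\[
Y_{i+1}\le C\Lambda w^{-3}\,64^i\,Y_i^{1+\frac1{2n}} .
\]
By \cite[Lemma 7.1]{Gi}, $Y_i\to0$ provided that $Y_0\le c\,(w^3/\Lambda)^{2n}$. Owing to \eqref{S'}, this is the case if $\delta=\delta(n)$ is small enough. Then $Y(\frac12)=0$. The set $S(\frac12)$ is open and $W>0$ in it, so it is empty. As $\psi\ge\frac58$ in $\BB_{1/2}$, we conclude that $\tau\le-w/8$ there. This proves \eqref{apriori}.

\medskip\noindent{\bf Step 5. Approximation.}
Let $B$, $\uu$ and $\sigma$ now be as in the statement, and set $E=\int_{\BB_2}\sigma\cdot\nabla\uu\,dx$. We take the constant in \eqref{tstar} at least as large as $e^{6n}$ and $|\BB_2|/\delta$, so that $E\le\delta\,t_*b(t_*)$. With $B_j$ as in Lemma \ref{approx}, define
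\[
\Gamma_j(\xi,\zeta)=B_j(|\xi|)+\Bt_j(|\zeta|)-\xi\cdot\zeta\ge0,
\]
and define $\Gamma$ in the same way from $B$.

Denote mollification by a superscript $\varepsilon$. By Jensen's inequality and \eqref{solution},
\[
|\sigma^\varepsilon\cdot\nabla\uu^\varepsilon|\le B(|\nabla\uu^\varepsilon|)+\Bt(|\sigma^\varepsilon|)\le(\sigma\cdot\nabla\uu)^\varepsilon .
\]
The right-hand side converges in $L^1(\BB_2)$. Hence $\int_{\BB_2}\Gamma(\nabla\uu^\varepsilon,\sigma^\varepsilon)\,dx\to0$ and $\int_{\BB_2}\sigma^\varepsilon\cdot\nabla\uu^\varepsilon dx\to E$ as $\varepsilon\to0$. By Lemma \ref{approx}(iii), if $\varepsilon_j\to0$ slowly enough, the functions $\uu_j=\uu^{\varepsilon_j}$ and $\sigma^{(j)}=\sigma^{\varepsilon_j}$ satisfy
\[
\gamma_j:=\int_{\BB_2}\Gamma_j(\nabla\uu_j,\sigma^{(j)})\,dx\to0,\qquad E_j:=\int_{\BB_2}\sigma^{(j)}\cdot\nabla\uu_j\,dx\to E .
\]
Choose $\lambda_j\in(0,1)$ such that $\lambda_j\to1$ and $\gamma_j/(1-\lambda_j)\to0$. Let $\vv_j\in\lambda_j\uu_j+W^{1,2}_0(\BB_2,\R^N)$ solve the system associated with $b_j$. Let $\zeta_j$ be the corresponding field $\sigma$, and $E_j'=\int_{\BB_2}\zeta_j\cdot\nabla\vv_j\,dx$. Since $\Gamma_j(\nabla\vv_j,\zeta_j)=0$,
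\[
\Gamma_j(\nabla\uu_j,\zeta_j)+\Gamma_j(\nabla\vv_j,\sigma^{(j)})=\Gamma_j(\nabla\uu_j,\sigma^{(j)})+(\sigma^{(j)}-\zeta_j)\cdot(\nabla\uu_j-\nabla\vv_j).
\]
Both $\sigma^{(j)}$ and $\zeta_j$ are divergence free. Integration therefore gives
\[
0\le\int_{\BB_2}\Gamma_j(\nabla\uu_j,\zeta_j)\,dx\le\gamma_j+(1-\lambda_j)\big(E_j-E_j'/\lambda_j\big).
\]
It follows that
\begin{equation}\label{limit}
\limsup_{j\to\infty}E_j'\le E,\qquad\int_{\BB_2}\Gamma_j(\nabla\uu_j,\zeta_j)\,dx\to0 .
\end{equation}

Let $t'>t_*$ be a continuity point of $b$. Then $E_j'\le\delta\,t'b_j(t')$ for large $j$, and \eqref{apriori} applies to $\vv_j$. By Lemma \ref{approx}(ii), $|\zeta_j|\le L_j$ in $\BB_{1/2}$, where
\[
\limsup_{j\to\infty}L_j\le L:=8\,b\big(e^{6n}\,b^{-1}(3\,b(t'))\big).
\]
Thus, in $\BB_{1/2}$,
\[
\Gamma_j(\nabla\uu_j,\zeta_j)\ge B_j(|\nabla\uu_j|)-\max_{0\le y\le L_j}\big(y|\nabla\uu_j|-\Bt_j(y)\big).
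\]
Since $\nabla\uu_j\to\nabla\uu$ a.e., Fatou's lemma, Young's inequality and \eqref{limit} show that
\[
B(|\nabla\uu|)=\max_{0\le y\le L}\big(y|\nabla\uu|-\Bt(y)\big)\qquad\text{a.e.\ in }\BB_{1/2}.
\]
So, at a.e.\ point, $|\nabla\uu|$ is a subgradient of $\Bt$ at some $y\le L$, whence $|\nabla\uu|\le b^{-1}(L)$. Letting $t'\downarrow t_*$, and using the right-continuity of $b$ and $b^{-1}$, we obtain \eqref{estimate}. Since $tb(t)\to\infty$, a number $t_*$ as in \eqref{tstar} always exists.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In this proof, $C$ may also depend on the $\Delta_2$-constants. We have $B(t)\le tb(t)\le B(2t)$, and likewise for $\Bt$. Hence $b(2t)\le Cb(t)$, $b^{-1}(2y)\le Cb^{-1}(y)$, and $b>0$ in $(0,\infty)$. It follows that $b^{-1}(b(t))\le Cb^{-1}(b(t)/2)\le Ct$. The right-hand side of \eqref{estimate} is therefore at most $Ct_*$. Moreover, $\sigma\cdot\nabla\uu\le CB(|\nabla\uu|)$. Unless $\nabla\uu=0$ in $\BB_{4R}$, choose $t_*$ so that $B(t_*)$ is a sufficiently large multiple of the mean of $B(|\nabla\uu|)$ over $\BB_{4R}$. Then \eqref{tstar} holds, and the conclusion follows.
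\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
After translation and scaling, it suffices to bound $\nabla\uu$ in $\BB_{1/4}$ when $\BB_2=\BB_2(0)\Subset\Omega$. As in Step 5, we choose mollifications $\uu_j\to\uu$ in $W^{1,1}(\BB_2,\R^N)$ such that
\[
\limsup_{j\to\infty}\int_{\BB_2}B_j(|\nabla\uu_j|)\,dx\le\int_{\BB_2}B(|\nabla\uu|)\,dx .
\]
In case (ii) we also require that $\int_{\BB_2}B_j(\lambda|\nabla\uu_j|)\,dx$ be bounded. Let $\vv_j$ minimize $\int_{\BB_2}B_j(|\nabla\vv|)\,dx$ in $\uu_j+W^{1,2}_0(\BB_2,\R^N)$. Let $\zeta_j$ be the corresponding field $\sigma$, and $W_j=\zeta_j\cdot\nabla\vv_j$.

\medskip\noindent{\bf Step 1. The limit of $\vv_j$.}
Given a continuity point $T$ of $b$, let $B^T$ agree with $B$ in $[0,T]$ and be affine with slope $b(T)$ in $[T,\infty)$. By convexity and Lemma \ref{approx},
\[
B_j(t)\ge B^T(t)-o(1)(1+t)\qquad\text{as }j\to\infty,
\]
uniformly in $t\ge0$. As $b(T)\to\infty$ when $T\to\infty$, the sequence $\nabla\vv_j$ is bounded in $L^1$ and equi-integrable. A subsequence of $\vv_j$ thus converges weakly in $W^{1,1}$ to some $\vv\in\uu+W^{1,1}_0(\BB_2,\R^N)$. By lower semicontinuity for $B^T$, and then letting $T\to\infty$,
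\[
\int_{\BB_2}B(|\nabla\vv|)\,dx\le\int_{\BB_2}B(|\nabla\uu|)\,dx .
\]
Comparing $\uu$ with $\frac12(\uu+\vv)$ shows that, at a.e.\ point, $B$ is affine between $|\nabla\uu|$ and $|\nabla\vv|$. Consequently,
\[
|\nabla\uu|\le b^{-1}\big(b(|\nabla\vv|)\big)\qquad\text{a.e.\ in }\BB_2 .
\]
It is thus enough to bound $\nabla\vv_j$ in $\BB_{1/4}$ uniformly in $j$. By \eqref{apriori}, rescaled to $\BB_1$, and Lemma \ref{approx}, this follows once we know that
\begin{equation}\label{Wbound}
\sup_j\int_{\BB_1}W_j\,dx<\infty .
\end{equation}

\medskip\noindent{\bf Step 2. Proof of \eqref{Wbound} in case (ii).}
Since $\dv\zeta_j=0$ and $\Bt_j(|\zeta_j|)\le W_j$, Young's inequality gives
\[
\lambda\int_{\BB_2}W_j\,dx=\int_{\BB_2}\zeta_j\cdot\lambda\nabla\uu_j\,dx\le\int_{\BB_2}W_j\,dx+\int_{\BB_2}B_j(\lambda|\nabla\uu_j|)\,dx .
\]
As $\lambda>1$, \eqref{Wbound} follows.

\medskip\noindent{\bf Step 3. Proof of \eqref{Wbound} in case (i).}
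Write $v$ for the scalar function $\vv_j$. Its norm in $L^1(\BB_2)$ is bounded uniformly in $j$. We first bound $m(s)=\sup_{\BB_s}v_+$. Let $\frac32\le s'<s\le\frac74$, and suppose that $m(s)>0$. Set
\[
k=\frac{m(s)}2,\qquad L=\frac k{s-s'},\qquad\phi=k+L(|x|-s')_+,\qquad A_h=\BB_s\cap\{v>\phi+h\}
\]
for $h\ge0$. Since $\phi\ge v$ on $\partial\BB_s$, comparison with $\min\{v,\phi+h\}$ in $\BB_s$ gives
\[
\int_{A_h}B_j(|\nabla v|)\,dx\le B_j(L)|A_h| .
\]
By Jensen's inequality, $\int_{A_h}|\nabla v|\,dx\le L|A_h|$. By the Sobolev inequality, the function $\Phi(h)=\int_{A_h}(v-\phi-h)\,dx$ satisfies
\[
\Phi(h)\le CL|A_h|^{1+\frac1n}=CL(-\Phi'(h))^{1+\frac1n}\qquad\text{for a.e.\ }h>0 .
\]
Hence $\Phi(h)=0$ for $h\ge CL|A_0|^{1/n}$. As $|A_0|\le\|v\|_{L^1(\BB_2)}/k$, Young's inequality yields
\[
m(s')\le k+CL|A_0|^{1/n}\le\tfrac34m(s)+C(s-s')^{-n}\|v\|_{L^1(\BB_2)} .
\]
By \cite[Lemma 6.1]{Gi}, $m(\frac32)\le C\|v\|_{L^1(\BB_2)}$. The same argument applies to $-v$. Thus $|v|\le H$ in $\BB_{3/2}$, with $H$ independent of $j$.

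Now let
\[
L=4H+2,\qquad\phi=-H-1+L(|x|-1)_+,\qquad A=\BB_{3/2}\cap\{v>\phi\}.
\]
Then $\BB_1\subset A$, and $\phi\ge v$ on $\partial\BB_{3/2}$. Testing the equation with $(v-\phi)_+\chi_{\BB_{3/2}}$, and treating separately the points where $|\nabla v|>2L$, we find
\[
\int_AW_j\,dx\le L\int_Ab_j(|\nabla v|)\,dx\le\frac12\int_AW_j\,dx+L\,b_j(2L)\,|\BB_2| .
\]
This proves \eqref{Wbound}.
\end{proof}

\end{document}
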